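\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cpx}{\mathbb C}
\newcommand{\sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Ind}{\operatorname{Ind}}

\begin{document}

\title[Obstructions from Reidemeister torsion]{New Obstructions to Non-negative Sectional Curvature from Reidemeister Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grove, Verdiani, Wilking and Ziller, and later He, found cohomogeneity one actions that preserve no metric of non-negative sectional curvature. We give an obstruction that needs no continuous symmetry. The Reidemeister torsion of a closed non-negatively curved $n$-manifold, for any character of large order, is a product of at most $C(n)$ factors $(1-z)^{\pm1}$ with $z$ a root of unity. It follows that in every odd dimension $n\ge5$ there are free cyclic quotients of the standard sphere with no metric of non-negative sectional curvature. For $n\geq7$ they can be chosen to have positive Ricci curvature.
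\end{abstract}

\maketitle

\section{Introduction}

Few reasons are known why a closed manifold with finite fundamental group should fail to carry a metric with $\sec\ge0$. Gromov \cite{Gr} bounded the Betti numbers of such a manifold in terms of its dimension. The fundamental group itself is restricted \cite{FY,KPT}. There are also the obstructions to positive scalar curvature, such as Hitchin's \cite{Hi}. Only the last kind can distinguish homotopy equivalent manifolds, see \cite{DT}, and it says nothing about manifolds with positive Ricci curvature.

More can be proved when the metric is required to have a large isometry group. Grove and Ziller \cite{GZ} constructed invariant non-negatively curved metrics on many cohomogeneity one manifolds. Grove, Verdiani, Wilking and Ziller \cite{GVWZ} showed that such metrics do not always exist, and C.~He \cite{He} enlarged their family of examples. The best known of these examples are among the Brieskorn manifolds
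\[
\Sigma(a_0,\dots,a_k)=\{z\in\Cpx^{k+1} : z_0^{a_0}+\dots+z_k^{a_k}=0,\ |z|=1\},
\]
and include the Kervaire spheres. Such an obstruction can disappear with the symmetry. According to the recent preprints \cite{CDNZ,HLY}, the Kervaire $9$-sphere even has a metric of positive curvature. So one would like to know whether there are further obstructions which apply to \emph{all} metrics on a manifold.

We show that Reidemeister torsion provides one. Let $\chi:\pi_1(M)\to U(1)$ be a character of finite order. If the twisted homology $H_*(M;\Cpx_\chi)$ vanishes, the torsion $\tau(M,\chi)$ is a non-zero complex number, defined up to a root of unity. We write $\doteq$ for equality up to a root of unity.

\begin{main}\label{thmA}
For every $n$ there is an integer $C=C(n)\geq 2$ with the following property. Let $M$ be a closed connected $n$-manifold with $\sec\ge0$, and let $\chi$ be a character of $\pi_1(M)$ of finite order $m>C$. Then $H_*(M;\Cpx_\chi)=0$ and
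\begin{equation}\label{eqmain}
\tau(M,\chi)\doteq\prod_{j=1}^{l}(1-z_j)^{\pm1},\qquad l\le C,\quad z_j\neq1,\quad z_j^{Cm}=1 .
\end{equation}
\end{main}

For given $n$ and $m$ this leaves finitely many possibilities. The torsions that occur within one homotopy type usually form an infinite set, and we obtain:

\begin{main}\label{thmB}
Let $M$ be a closed connected $n$-manifold with $\sec\ge0$ and finite fundamental group $\Gamma$.
\begin{enumerate}
\item Suppose that no prime $\le C(n)$ divides $|\Gamma|$. Then the closed non-negatively curved manifolds homotopy equivalent to $M$ fall into finitely many simple homotopy types. If $n\ge5$ is odd, those which are $h$-cobordant to $M$ fall into finitely many diffeomorphism types.
\item Suppose that $n\ge5$ is odd, $M$ is orientable, and $|\Gamma|$ exceeds a constant depending only on $n$. Then $M$ is $h$-cobordant to infinitely many pairwise non-homeomorphic manifolds $M'$ that admit no metric with $\sec\ge0$. Each $M'$ admits positive scalar curvature and has the same universal cover as $M$, and $M'\times\sph^3$ is diffeomorphic to $M\times\sph^3$.
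\end{enumerate}
\end{main}

Part (2) applies to every spherical space form of dimension at least $5$ with large fundamental group. In particular the standard sphere has free actions of finite cyclic groups that preserve no metric with $\sec\geq 0$.

Brieskorn manifolds give explicit examples. Let $d=\operatorname{lcm}(a_0,\dots,a_k)$. The circle acts on $\Sigma(a_0,\dots,a_k)$ by $z_j\mapsto\lambda^{d/a_j}z_j$, and its subgroup $\Z_p$ acts freely when the prime $p$ does not divide $d$.

\begin{main}\label{thmC}
Let $n=2s+5$ with $s\ge0$. There is a constant $A=A(n)$ such that the following holds for every prime $p>A$.
\begin{enumerate}
\item If $a>A$ is prime to $30p$, the $n$-dimensional homotopy lens space
\[
\Sigma(\underbrace{2,\dots,2}_{s},3,5,a,a)/\Z_p
\]
admits no metric with $\sec\geq0$. It admits positive Ricci curvature if $n\ge7$, and it is covered by the standard sphere for infinitely many $a$.
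\item If $n\ge9$, infinitely many $n$-dimensional homotopy lens spaces with fundamental group $\Z_p$ admit a Sasaki--Einstein metric but no metric with $\sec\geq0$.
\end{enumerate}
\end{main}

Sha and Yang \cite{SY} separated positive Ricci curvature from $\sec\ge0$ by means of large Betti numbers. The manifolds in Theorem \ref{thmC} have the homotopy type of spaces of constant curvature. To our knowledge, they are the first Ricci positive manifolds for which $\sec\ge0$ is excluded by something other than their homotopy type. Under a lower volume bound, finiteness of simple homotopy types is known \cite{GPW}, so the content of Theorem \ref{thmA} lies in the collapsed case.

The proof uses Yamaguchi's approach to Gromov's theorem by repeated rescaling \cite{Ya}, Perelman's concave functions \cite{Pe}, and the idea of Kapovitch, Petrunin and Tuschmann \cite{KPT} of controlling deck transformations by gradient flows. Rescaling cuts a manifold into boundedly many pieces, but gives no control of the gluing maps. Torsion in general depends on these maps. The new point is that for a character of large order the process can be stopped while every piece is still acyclic, and then the gluing maps do not enter. The pieces at which it stops fiber over a circle. Either their fiber is acyclic, or the eigenvalues of their monodromy are roots of unity.

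The method has limits. The constants come from compactness and are not explicit. Nothing is obtained for simply connected manifolds. The obstruction also applies to almost non-negative curvature, see Theorem \ref{thmgeneral}, so it does not separate that condition from $\sec\ge0$.

\smallskip

Section \ref{secprelim} collects facts about torsion and about convergence. Section \ref{seccover} states the general theorem and constructs the coverings. Section \ref{secmono} treats the pieces that fiber over a circle, and Section \ref{secproof} proves the general theorem. Theorems \ref{thmB} and \ref{thmC} are proved in Section \ref{secexamples}, using a computation given in Appendix \ref{app}.

\section{Preliminaries}\label{secprelim}

\subsection{Torsion}
We refer to \cite{Mi1,Tu}. All characters have finite order. The \emph{order of $\chi$ on} a subset is the order of its restriction to the first homology of that subset. A finite complex $X$ is \emph{acyclic} if $H_*(X;\Cpx_\chi)=0$. We normalize the torsion so that a circle with holonomy $z\neq1$ has $\tau\doteq1-z\doteq 1-z^{-1}$. We use four standard properties.

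\begin{itemize}
\item[(T1)] Torsion is invariant under homeomorphisms \cite{Ch}. A homotopy equivalence with Whitehead torsion $\sigma$ changes it by the factor $\det\chi(\sigma)^{\pm1}$.

\item[(T2)] Suppose $X$ is a union of subcomplexes $X_1,\dots,X_l$, and all intersections $X_I=\bigcap_{a\in I}X_a$, $I\ne\emptyset$, are acyclic. Then $X$ is acyclic and $\tau(X)\doteq\prod_I\tau(X_I)^{(-1)^{|I|+1}}$. The empty set has torsion $1$.

\item[(T3)] Let a compact manifold $N$ fiber over the circle with connected fiber $F$, and let $T_q$ be the monodromy on $H_q(F;\Cpx_\chi)$. If no $T_q$ has the eigenvalue $1$, then $N$ is acyclic and $\tau(N)\doteq\prod_q\det(1-T_q)^{(-1)^q}$, see \cite{Mi2,Fr}.

\item[(T4)] Let $M$ and $M'$ be closed oriented manifolds of odd dimension, joined by an $h$-cobordism with torsion $\sigma\in\Wh(\Gamma)$, where $\Gamma=\pi_1(M)$ is finite. Let $\chi$ be a character of a subgroup $H\subset\Gamma$ for which the covering space $M_H$ is acyclic, and put $\rho=\Ind_H^\Gamma\chi$. By the duality theorem \cite[\S\S10, 12]{Mi1},
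\[
|\tau(M'_H,\chi)|=|\tau(M_H,\chi)|\cdot|\det\rho(\sigma)|^{\pm2}.
\]
\end{itemize}

In (T3), let $N'\to N$ be the covering associated with the kernel of $\chi$ on $\pi_1(F)$, and let $\gamma\in\pi_1(N)$ project to a generator of $\pi_1(\sph^1)$. Then $H_q(F;\Cpx_\chi)$ is a summand of $H_q(N';\Cpx)$, and $T_q$ is the restriction of $\chi(\gamma)^{\pm1}\gamma_*^{\pm1}$. The signs depend on conventions and will not matter.

\subsection{Convergent sequences}
To avoid passing to subsequences we fix a non-principal ultrafilter on $\mathbb N$. Limits, and the words \emph{for almost all $i$}, refer to it. Statements about the $i$-th term of a sequence are meant for almost all $i$. Thus a sequence of positive numbers is either bounded or tends to infinity.

By a \emph{sequence} $(M_i,p_i)\to(Y,p)$ we mean pointed connected Riemannian $n$-manifolds with $\sec\ge-1$ such that, for each $R$, the ball $\bar B(p_i,R)$ is compact for almost all $i$. We allow incomplete manifolds in order to use local coverings. The usual comparison theorems hold on balls of bounded radius, and on balls whose radii grow slowly enough. The limit $Y$ is a complete Alexandrov space of dimension at most $n$, see \cite{BGP}. We always assume that $Y$ is not a point. The sequence is \emph{almost non-negatively curved} if $\sec_{M_i}\ge-\eps_i$ with $\eps_i\to0$.

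\subsection{Semiconcave functions}
We refer to \cite{Pet}. A function is $\lambda$-concave if its second derivative along unit speed geodesics is at most $\lambda$. The time one gradient flow of such a function is locally $e^\lambda$-Lipschitz. If uniformly Lipschitz and uniformly semiconcave functions on $M_i$ converge to a function on $Y$, we call them \emph{lifts} of that function. Their gradient flows then converge too. The following is due to Perelman \cite{Pe}, see also \cite{Ka} and \cite[\S7.1]{Pet}.

\begin{lem}\label{lemconcave}
For each $y\in Y$ there are $\rho>0$ and a strictly concave function $g$ on $B(y,4\rho)$ with $g(y)>0$ and $\{g\ge0\}\subset B(y,\rho)$. It is a minimum of finite sums of increasing concave functions of distance functions, and so it has lifts to $M_i$.
\end{lem}

The lifts need not be concave, and we never use that they are.

On a Riemannian manifold, let $\Uparrow_x^y$ be the set of unit directions of minimal geodesics from $x$ to $y$. If $f$ is semiconcave, $df_x(v)$ is concave in $v$ and lower semicontinuous in $(x,v)$. So $df_x(v)>0$ is an open convex condition. The same is true of the condition that $v$ makes an acute angle with all of $\Uparrow_x^y$. Vectors satisfying such conditions can be glued to smooth vector fields by a partition of unity.

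\begin{lem}\label{lemcollar}
Let $f$ be the minimum of finitely many semiconcave functions $f_a$. Suppose $N=\{f\ge0\}$ is compact, $f>0$ on $\bar B(y,r)$, and
\begin{enumerate}
\item $df_x(u)>0$ for all $x\in N\setminus B(y,r)$ and $u\in\,\Uparrow_x^y$;
\item if $d(x,y)=r$, any two elements of $\Uparrow_x^y$ make an acute angle.
\end{enumerate}
Then $N$ is obtained from $\bar B(y,r)$ by attaching a collar.
\end{lem}

\begin{proof}
Glue the directions $u$ to a vector field $\xi$ with $df(\xi)>0$ on $N\setminus B(y,r)$ that points strictly into the ball along its boundary. Since $f$ increases at a definite rate, each trajectory in $N\setminus B(y,r)$ runs from $\{f=0\}$ to the boundary of the ball and meets each of them once.
\end{proof}

Smoothing by convolution \cite{GW,GS} preserves finitely many inequalities $df_a(\xi)>0$ on compact sets. In the proof above they hold wherever $f_a$ is close to $f$. Hence the lemma remains true if the $f_a$ are replaced by close smoothings, and these can be taken with zero sets in general position. \emph{We always make this replacement when we define a set by lifts.} Our sets are therefore compact manifolds with corners, and they can be triangulated compatibly. Attaching a collar does not change the homology, the order of a character or, by (T1), the torsion.

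\section{Convex Coverings and Rescaling}\label{seccover}

Theorem \ref{thmA} is a special case of the following result.

\begin{thm}\label{thmgeneral}
Given $n$ and $D$, there is an integer $C$ such that the conclusion of Theorem \ref{thmA} holds for every closed connected Riemannian $n$-manifold $M$ satisfying one of the following:
\begin{enumerate}
\item $\sec\cdot\diam^2\ge-1/C$;
\item $\sec\ge-1$, $\diam\le D$ and $H_1(M;\Q)=0$.
\end{enumerate}
\end{thm}

\begin{rem}
The condition on $H_1$ cannot be dropped in (2). A closed hyperbolic surface has characters of every order and is acyclic for none of them.
\end{rem}

This section contains the part of the proof that does not involve the character. We begin with Yamaguchi's rescaling theorem \cite[Theorem 3.2]{Ya}. His argument is included for completeness.

\begin{lem}[Yamaguchi]\label{lemrescale}
Let $M_i\to Y$, $\dim Y=k$ and $y\in Y$. There are points $y_i\to y$ and numbers $\delta_i\ge0$ tending to zero such that, for every small $r>0$:
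\begin{enumerate}
\item condition (2) of Lemma \ref{lemcollar} holds for $B(y_i,r)$, and $d(y_i,\cdot)$ has no critical values on $\bar B(y_i,r)$ larger than $\delta_i$;
\item either $\delta_i=0$, or the limit of $(\delta_i^{-1}M_i,y_i)$ has dimension larger than $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a finite $\pi/10$-net $\{v_\alpha\}$ in the space of directions at $y$, which has dimension $k-1$. For small $\eta$, the $\pi/10$-ball about each $v_\alpha$ contains at least $c\eta^{1-k}$ geodesic directions that are $\eta$-separated, where $c>0$ does not depend on $\eta$. Choose points $q_{\alpha\beta}$ on these geodesics, so close to $y$ that for fixed $\alpha$ their comparison angles at $y$ exceed $\eta/2$. The function
\[
\min_\alpha\ \operatorname{average}_\beta\,\big(d(q_{\alpha\beta},\cdot)-d(q_{\alpha\beta},y)\big)
\]
has a strict local maximum at $y$. Lift it using points $q^i_{\alpha\beta}\to q_{\alpha\beta}$, and let $y_i\to y$ be a maximum point of the lift on a small ball of fixed radius.

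Small balls about $y$ are close to balls in the tangent cone. So there is $r_0$ such that each $x$ with $0<d(x,y)\le r_0$ has a point $x'$ with comparison angle $\tilde\angle yxx'>\pi-\frac1{10}$. Let $\delta_i$ be the largest critical value of $d(y_i,\cdot)$ in $[0,r_0]$. Toponogov's theorem gives $\delta_i\to0$ and (1).

Suppose $\delta_i>0$, and let $(Y',y')$ be the rescaled limit. The functions
$\delta_i^{-1}\big(d(q^i_{\alpha\beta},\cdot)-d(q^i_{\alpha\beta},y_i)\big)$
converge to concave functions $f_{\alpha\beta}$ on $Y'$. Critical points at distance $\delta_i$ from $y_i$ converge to a point $x$ with $d(x,y')=1$, and hinge comparison gives $f_{\alpha\beta}(x)\ge0$. So every $f_{\alpha\beta}$ is non-negative on a segment $y'x$. Let $z$ be its midpoint. By the choice of $y_i$, there is an $\alpha$ for which the average of the $f_{\alpha\beta}(z)$ is at most zero. For this $\alpha$ all $f_{\alpha\beta}$ vanish on the segment.

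Geodesics to the $q^i_{\alpha\beta}$ converge to rays from $z$ along which $f_{\alpha\beta}$ decreases with unit speed. These rays make angles at least $\pi/2$ with both halves of the segment, so they are perpendicular to it. Their directions are $\eta/2$-separated. If $\dim Y'\le k$, the directions perpendicular to the segment form a space of curvature $\geq1$ and dimension at most $k-2$. Then $c\eta^{1-k}\le c'(k)\eta^{2-k}$, which is false for small $\eta$.
\end{proof}

Now let $(M_i,p_i)\to(Y,p)$ be almost non-negatively curved, with $Y$ non-compact. Directions from $p$ to distant points are close to directions of rays. Hence there are finitely many rays $\gamma_j$ from $p$ and a number $R_0>1$ such that the concave function
\[
h=\min_j\lim_{t\to\infty}\big(d(\gamma_j(t),\cdot)-t\big)
\]
satisfies $h(x)\le-0.9\,d(p,x)$ for $d(p,x)\ge R_0$. It is $1$-Lipschitz and $h(p)=0$. It has lifts
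$h_i=\min_j\big(d(q_{ij},\cdot)-d(q_{ij},p_i)\big)$,
where $q_{ij}$ approximates $\gamma_j(t_i)$ and $t_i\to\infty$ slowly. On balls of any fixed radius, $h_i$ is $o(1)$-concave.

\begin{defn}
For $R>R_0$, the sets
\[
N_i=N_i(R)=\{x\in\bar B(p_i,2R):h_i(x)\ge-R\}
\]
are called \emph{Busemann domains} of the sequence. If $Y$ is compact, we take $h=0$, $h_i=0$ and $R>\diam Y$, so that $N_i=M_i$.
\end{defn}

Let $Y$ be non-compact, $x\in N_i\setminus B(p_i,R_0)$ and $u\in\,\Uparrow_x^{p_i}$. Almost concavity gives $dh_i(u)\ge0.8$. If $w$ is the direction to a point $q_{ij}$ realizing the minimum at $x$, then $u$ makes an angle less than $\pi/4$ with $-w$. So Lemma \ref{lemcollar} applies, and
\begin{equation}\label{eqball}
N_i(R)\ \text{ is obtained from }\ \bar B(p_i,R_0)\ \text{ by attaching a collar.}
\end{equation}
In particular $N_i(R)$ is connected, and $N_i(R)\subset N_i(R')$ is a homotopy equivalence for $R<R'$.

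\begin{prop}\label{propcover}
Let $M_i\to Y$ with $\dim Y=k$. Suppose that the $N_i$ are Busemann domains, or that $Y$ is compact and $N_i=M_i$. Then $N_i$ is the union of a fixed number of subcomplexes such that each non-empty intersection $N_{i,I}$ of them has the following properties.
\begin{enumerate}
\item It contains a ball $B(y_i,r)$ with $r>0$ independent of $i$.
\item Up to collars, it is either a disk or a Busemann domain of an almost non-negatively curved rescaling of $M_i$ whose limit has dimension larger than $k$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $g_0=h+R$, with $h=0$ in the compact case. Cover $\{g_0\ge0\}$ by finitely many sets $\{g_a>0\}$, $a\geq1$, with $g_a$ as in Lemma \ref{lemconcave}. Scale these functions so that $g_a<R$. Our subcomplexes are $N_i\cap\{g_{a,i}\ge0\}$, where $g_{a,i}$ is a lift of $g_a$.

For a non-empty set $I$ of indices $a\ge1$, let $f$ be the minimum of $g_0$ and the $g_a$, $a\in I$, and let $f_i$ be the corresponding lift. Then $N_{i,I}=\{f_i\ge0\}$. At a zero of $g_0$ one can increase $g_0$ by moving towards $p$. So, after subtracting a small constant from every $g_a$ with $a\ge1$, no such $f$ has maximum exactly zero. If $\{f\ge0\}$ is empty, so is $N_{i,I}$.

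Suppose $\max f>0$. The maximum point $y$ is unique. Otherwise, by strict concavity, all $g_a$ with $a\in I$ would exceed $\max f$ between two maximum points. Then $g_0$ would have a local maximum there of value less than $R$, which contradicts its concavity and $g_0(p)=R$.

Take $y_i$, $\delta_i$ and a small $r$ from Lemma \ref{lemrescale}, with $f>0$ on $\bar B(y,r)$. Let $x_i\in N_{i,I}\setminus B(y_i,r)$ and $u_i\in\,\Uparrow_{x_i}^{y_i}$. The corresponding geodesics converge to a segment from some $x\ne y$ to $y$. The restrictions of $f_i$ to them are uniformly semiconcave and converge to a concave function. Therefore
\[
\lim df_i(u_i)\ge\frac{f(y)-f(x)}{d(x,y)}>0 .
\]
By Lemma \ref{lemcollar}, $N_{i,I}$ is $\bar B(y_i,r)$ with a collar attached.

If $\delta_i=0$, this ball is a disk by the isotopy lemma \cite{GS}. Otherwise it is $\bar B(y_i,R_0\delta_i)$ with a collar attached, for any fixed $R_0>1$. The sequence $(\delta_i^{-1}M_i,y_i)$ is almost non-negatively curved and has a non-compact limit of dimension larger than $k$. Now (2) follows from \eqref{eqball}.
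\end{proof}

\section{Restrictions on the Monodromy}\label{secmono}

Let $(M_i,p_i)\to(Y,p)$ be a sequence with characters $\chi_i$. Let $(\hat M_i,\hat p_i)$ be the cyclic covering associated with $\ker\chi_i$. For $\rho>0$, let $G_i(\rho)$ be the set of deck transformations that move $\hat p_i$ by at most $\rho$. We call the characters \emph{discrete} if $|G_i(\rho)|$ is bounded for every $\rho$.

\begin{lem}\label{lemnondiscrete}
If the characters are not discrete, then $\chi_i$ has unbounded order on $B(y_i,r)$, for every $r>0$ and all points $y_i$ at bounded distance from $p_i$.
\end{lem}

\begin{proof}
Choose $\rho$ with $|G_i(\rho)|\to\infty$, and lifts $\hat y_i$ at bounded distance from $\hat p_i$. The points $g\hat y_i$, $g\in G_i(\rho)$, lie in a ball of bounded radius. By volume comparison, this ball is covered by boundedly many balls of radius $r/4$. Hence unboundedly many deck transformations move $\hat y_i$ by less than $r$. Each of them is the value of $\chi_i$ on a loop in $B(y_i,r)$.
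\end{proof}

For the rest of this section, $N_i$ is as in Proposition \ref{propcover} and we assume:
\begin{equation}\label{eqassume}
\text{the characters are discrete, and $\chi_i$ has unbounded order on $N_i$.}
\end{equation}

\subsection{An infinite cyclic covering}
Let $G$ be the group of sequences of deck transformations that move $\hat p_i$ by a bounded amount. Two sequences are identified if they agree for almost all $i$. This abelian group acts isometrically on the limit $\hat Y$ of $\hat M_i$, with quotient $Y$. By discreteness, only finitely many of its elements move $\hat p$ by at most a given distance.

The group $G$ is infinite. Indeed, $N_i$ lies in a ball $B(p_i,\rho)$ of fixed radius, and every loop in this ball is homologous to a sum of loops at $p_i$ of length at most $2\rho+1$. So the values of $\chi_i$ on $N_i$ lie in the group generated by $G_i(2\rho+1)$. If $G$ were finite, this group would have order at most $|G|$, contrary to \eqref{eqassume}.

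A surjection $\phi:G\to\Z$ is trivial on the stabilizers, which are finite. So it defines a connected infinite cyclic covering $\bar Y=\hat Y/\ker\phi\to Y$. Over a compact set, this covering is given by an integral cocycle on a finite cover by small balls. The same cocycle defines infinite cyclic coverings over the corresponding parts of $M_i$, and these converge to $\bar Y$. A loop of class $1\in\Z$ in $Y$ is approximated by loops of class $1$ in $M_i$.

\begin{lem}\label{lemsplit}
Assume \eqref{eqassume}.
\begin{enumerate}
\item If $Y$ is compact, then $H_1(M_i;\Q)\neq0$.
\item If the sequence is almost non-negatively curved, $\phi$ can be chosen so that $\bar Y=\R\times Y_1$ isometrically. The generator $t$ of the deck group preserves the splitting and acts on $\R$ by a non-trivial translation, and the pull-back of $h$ is constant along the $\R$-factor.
\end{enumerate}
\end{lem}

\begin{proof}
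In (1), $G$ acts cocompactly and is therefore finitely generated. Being infinite and abelian, it surjects onto $\Z$. By the discussion above, so does $\pi_1(M_i)$.

In (2), the pull-back $\hat h$ of $h$ to $\hat Y$ is a limit of $o(1)$-concave functions, so it is concave. The convex set $K=\{\hat h\ge0\}$ is $G$-invariant with compact quotient, and is non-compact since $G$ is infinite. The splitting theorem gives, as in \cite{CG}, that $K=\R^b\times K_0$ with $K_0$ compact and $b\ge1$. The image of $G$ in the isometry group of $\R^b$ is an abelian crystallographic group, hence a lattice of translations.

Choose a primitive vector of the dual lattice. It defines a surjection $\phi:G\to\Z$ and a line in $K$ through $\hat p$. This line splits off $\hat Y$. The group $G$ maps it to parallel lines, so $G$ preserves the splitting and translates the line factor by a fixed multiple of $\phi$. The function $\hat h$ is bounded on the line, and on all its parallels since it is Lipschitz. By concavity it is constant on each of them. Now divide by $\ker\phi$.
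\end{proof}

From now on the sequence is almost non-negatively curved. We rescale by a constant so that $t$ translates by $1$. Let $\theta:\bar Y\to\R$ be the projection and let $\bar p=(0,q)$ be the base point. Then $h=0$ on $\R\times\{q\}$, and each set $\{h\geq-c\}$ in $\bar Y$ is the product of $\R$ with a compact set.

If $Y$ is non-compact, we replace $M_i$ by the interior of $N_i(\rho_i)$, where $\rho_i\to\infty$ slowly. This does not change the limit. After this replacement $N_i\subset M_i$ is a homotopy equivalence, and the infinite cyclic covering $\bar M_i\to M_i$ is defined everywhere. We write $\bar N_i$ for the preimage of $N_i$, and keep the names $t$ and $h_i$ on $\bar M_i$. A partition of unity gives smooth functions $\theta_i$ on $\bar M_i$ that converge to $\theta$ and satisfy $\theta_i\circ t=\theta_i+1$.

\subsection{The fibration}

\begin{lem}\label{lemfibration}
$N_i$ fibers over the circle, and $\bar N_i\cong F_i\times\R$, where the fiber $F_i\subset\bar N_i$ is connected and $|\theta_i|\le1$ on $F_i$.
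\end{lem}

\begin{proof}
Fix a large number $\ell$. For $x\in\bar N_i$, let $S^\pm(x)$ be the set of points $y$ over $\bar B(p_i,2R)$ with $|\theta_i(y)-\theta_i(x)\mp\ell|\le2$. In the limit, $x$ and $S^\pm(x)$ lie in the product of $\R$ with a compact set that does not depend on $\ell$. So if $\ell$ is large, all $y^\pm\in S^\pm(x)$ satisfy
\begin{equation}\label{eqstrain}
\tilde\angle y^+xy^->\pi-0.01,\qquad |d(x,y^+)-\theta_i(y^+)+\theta_i(x)|<0.1 .
\end{equation}
This is uniform in $x$, by invariance under $t$. Let $U(x)$ consist of the directions of minimal geodesics from $x$ to points of $S^+(x)$, and the negatives of those to points of $S^-(x)$. By Toponogov's theorem, $U(x)$ has diameter less than $0.05$.

Both sets $S^\pm(x)$ contain points close to $\R\times\{q\}$, where $h_i$ is close to zero. If $x$ is near $\partial\bar N_i$ and $u$ is a direction to such a point, almost concavity gives $dh_i(u)>0$. Gluing these directions on $N_i$, we obtain smooth vector fields $\xi^+$ and $\xi^-$ of length at most one. Both point strictly inward along $\partial N_i$, and $\xi^+$ and $-\xi^-$ are within $0.1$ of every vector in $U(x)$. A suitable convex combination $\xi$ of $\xi^+$ and $-\xi^-$, with smooth coefficients, is tangent to $\partial N_i$. It is still within $0.1$ of every vector in $U(x)$.

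Let $\psi_s$ be the flow of $\xi$ on $\bar N_i$. Given $x$, choose $y\in S^+(x)$ with $\theta_i(y)$ close to $\theta_i(x)+\ell$. Then $y\in S^+(\psi_sx)$ for $0\le s\le1$, and so $d(y,\psi_1x)\le d(y,x)-0.9$. By \eqref{eqstrain}, $\theta_i(\psi_1x)\ge\theta_i(x)+0.7$. The average
\[
\Theta=\int_0^1\theta_i\circ\psi_s\,ds
\]
therefore satisfies $d\Theta(\xi)=\theta_i\circ\psi_1-\theta_i>0$. Also $\Theta\circ t=\Theta+1$ and $|\Theta-\theta_i|\le1$. Since $\xi$ is tangent to the boundary, $\Theta$ induces a fiber bundle $N_i\to\R/\Z$ with fiber $F_i=\Theta^{-1}(0)$. The fiber is connected because $\bar N_i$ is.
\end{proof}

In particular $F_i\subset\bar M_i$ is a homotopy equivalence. Let $M_i'\to\bar M_i$ be the finite covering associated with the kernel of $\chi_i$, and let $F_i'$ be the preimage of $F_i$. The covering $M_i'\to M_i$ is regular. Choose $\gamma_i\in\pi_1(M_i)$ acting on $\bar M_i$ as $t$. The next lemma is a version of the gradient push of \cite{KPT}.

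\begin{lem}\label{lemspectral}
The spectral radius of $\gamma_i^{-1}$ on $H_*(M_i';\R)$ is at most $1+o(1)$.
\end{lem}

\begin{proof}
Distance functions from far points near $\R\times\{q\}$ give $o(1)$-concave lifts $f_i^\pm$ of $\pm\theta$. On the part of $\bar N_i(R+3)$ where $|\theta_i|\le10$, put
\[
H_i=\min\{h_i+R+1,\ 3+f_i^+,\ 3+f_i^-\},\qquad W_i=\{H_i\ge0\}.
\]
No smoothing is needed here. The set $W_i$ is compact and contains $F_i$.

Let $\Phi_i$ and $\Psi_i$ be the time one gradient flows of $f_i^+$ and $H_i$. The maps $\Phi_i$ converge to the translation $(s,y)\mapsto(s+1,y)$. So $t^{-1}\Phi_i$ converges to a map that preserves $h$ and $\theta$, and $H_i\ge-o(1)$ on $t^{-1}\Phi_i(W_i)$. The function $H_i$ is $o(1)$-concave and at least $1$ at the base point. Hence its gradient is bounded away from zero where $-1\le H_i\le0$. It follows that
\[
g_i=\Psi_i\circ t^{-1}\circ\Phi_i
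\]
maps $W_i$ into itself. It is homotopic to $t^{-1}$ as a map into $\bar M_i$, and it is locally $L_i$-Lipschitz with $1\leq L_i\to1$.

Lift the homotopy to $M_i'$, starting from $\gamma_i^{-1}$. We get a locally $L_i$-Lipschitz self-map $g_i'$ of the compact preimage of $W_i$. Every class in $H_k(M_i';\R)$ is represented by a Lipschitz cycle $c$ in $F_i'$, and $\gamma_i^{-j}[c]$ is represented by $(g_i')^jc$. For fixed $i$ and any closed $k$-form $\omega$ on $M_i'$,
\[
\Big|\int_{(g_i')^jc}\omega\Big|\le\operatorname{const}\cdot L_i^{kj}\qquad\text{for all }j\geq1 .
\]
So the spectral radius is at most $L_i^n$.
\end{proof}

\section{Proof of Theorem \ref{thmgeneral}}\label{secproof}

Call subcomplexes $N_i\subset M_i$ \emph{controlled} if they are acyclic and there is an integer $C$, independent of $i$, such that $\tau(N_i,\chi_i)$ is a product of at most $C$ factors $(1-z)^{\pm1}$ with $z\ne1$ and $z^C\in\chi_i(\pi_1M_i)$. One may replace $C$ by any multiple.

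\begin{prop}\label{propmain}
Let $N_i$ be Busemann domains of an almost non-negatively curved sequence $M_i\to Y$.
\begin{enumerate}
\item The dimension of $H_*(N_i;\Q)$ is bounded.
\item If characters $\chi_i$ of $\pi_1(M_i)$ have unbounded order on $N_i$, then the $N_i$ are controlled.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is a form of Gromov's theorem. It follows from Proposition \ref{propcover} and the Mayer--Vietoris sequence, by downward induction on $\dim Y\le n$.

For (2), let $e(Y)$ be the dimension of the maximal Euclidean factor of $Y$. We use downward induction on the pair $(\dim Y,e(Y))$ in lexicographic order. There are finitely many such pairs.

\smallskip
\textsc{Case 1:} The characters are not discrete. Take the covering of Proposition \ref{propcover}. By Lemma \ref{lemnondiscrete}, $\chi_i$ has unbounded order on every non-empty $N_{i,I}$. So $N_{i,I}$ is not a disk. Up to collars it is a Busemann domain for a limit of larger dimension, and it is controlled by induction. By (T2), the $N_i$ are controlled.

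\smallskip
In the remaining cases \eqref{eqassume} holds, and we use the notation of Section \ref{secmono}. Replacing $M_i$ by an open subset, as we did there, only makes $\chi_i(\pi_1M_i)$ smaller.

\smallskip
\textsc{Case 2:} The characters are discrete and have unbounded order on $F_i$. Write $Y=\R^e\times Y_0$ with $e=e(Y)$. Then $\bar Y=\R^e\times\bar Y_0$ for a covering $\bar Y_0$ of $Y_0$. The line $\R\times\{q\}$ has bounded image in $Y$, so it is a line in $\bar Y_0$. Thus $\dim\bar Y=\dim Y$ and $e(\bar Y)>e(Y)$.

The $F_i$ lie at bounded distance from the base point, hence in Busemann domains $D_i$ of the sequence $\bar M_i$. The pulled back characters have unbounded order on $D_i$, so $D_i$ is acyclic by induction. The composition $F_i\subset D_i\subset\bar M_i$ is a homotopy equivalence. Hence $F_i$ is acyclic too. By (T3), $N_i$ is acyclic and $\tau(N_i)\doteq1$.

\smallskip
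\textsc{Case 3:} The characters are discrete and have bounded order on $F_i$. Then $M_i'\to\bar M_i$ has bounded degree. Since $F_i$ carries $\pi_1(\bar M_i)$ and lies in a ball of bounded radius, the deck group is generated by loops of bounded length. So $F_i'$ lies at bounded distance from a base point, hence in Busemann domains $D_i'$ of the sequence $M_i'$. The composition $F_i'\subset D_i'\subset M_i'$ is a homotopy equivalence. By (1), $H_*(M_i';\Q)$ has bounded dimension.

The characteristic polynomial of $\gamma_i^{-1}$ on this space is monic and integral, and has bounded degree. Its roots are non-zero, and by Lemma \ref{lemspectral} they have modulus at most $1+o(1)$. Only finitely many polynomials can occur, so the polynomial is the same for almost all $i$. Its roots then lie in the closed unit disk. By Kronecker's theorem they are roots of unity, of orders independent of $i$.

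Hence the monodromy in (T3) has boundedly many eigenvalues, each of the form $z=\chi_i(\gamma_i)^{\pm1}\eta$ with $\eta$ in a fixed finite group of roots of unity. The character $\chi_i$ has unbounded order on $N_i$ and bounded order on $F_i$, so $\chi_i(\gamma_i)$ has unbounded order. Thus $z\ne1$, and (T3) shows that the $N_i$ are controlled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgeneral}]
Suppose the theorem is false, and let $(M_i,\chi_i)$ be a counterexample for $C=i!$. The orders of the $\chi_i$ are unbounded. It suffices to show that the $M_i$ are controlled, since any fixed integer divides $i!$ for large $i$.

If condition (1) holds for almost all $i$, rescale to diameter one. The sequence is almost non-negatively curved with compact limit, and Proposition \ref{propmain} applies to $N_i=M_i$.

Otherwise condition (2) holds for almost all $i$. Scaling up, we may assume $\diam M_i=D$. By Lemma \ref{lemsplit}(1), the characters are not discrete. Apply Proposition \ref{propcover} to $N_i=M_i$. As in Case 1, Lemma \ref{lemnondiscrete} and Proposition \ref{propmain} show that all non-empty intersections are controlled. By (T2), so are the $M_i$.
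\end{proof}

\section{Examples From $h$-Cobordisms and Brieskorn Manifolds}\label{secexamples}

\begin{proof}[Proof of Theorem \ref{thmB}]
(1) The group $\Wh(\Gamma)$ is finitely generated. An element $\sigma$ has finite order if $|\det\rho(\sigma)|=1$ for all unitary representations $\rho$, see \cite[\S\S6, 8]{Mi1}. By Artin's induction theorem it is enough to test $\rho=\Ind_H^\Gamma\chi$ with $H$ cyclic. The trivial character may be left out, since it induces an integral representation. So finitely many values for each of the remaining numbers $|\det\rho(\sigma)|$ leave finitely many $\sigma$.

Let $M'$ have $\sec\ge0$ and be homotopy equivalent to $M$. Every non-trivial character $\chi$ of a cyclic subgroup $H$ has order larger than $C(n)$. Theorem \ref{thmA}, applied to $M'_H$, puts $|\tau(M'_H,\chi)|$ in a fixed finite set. By (T1), the Whitehead torsion of a homotopy equivalence $M'\to M$ lies in a fixed finite set. Two manifolds with the same such torsion are simple homotopy equivalent.

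Now let $n\ge5$ be odd. Since $|\Gamma|$ is odd, $M$ is orientable. By (T4), an $h$-cobordism from $M$ to a non-negatively curved manifold has torsion in a fixed finite set. An $h$-cobordism on $M$ is determined by its torsion \cite[\S11]{Mi1}.

\smallskip
(2) By Fukaya and Yamaguchi \cite{FY}, $\Gamma$ has a subgroup, of index bounded in terms of $n$, with a subnormal series of length at most $n$ and cyclic quotients. If $|\Gamma|$ is large, one of these quotients is large compared with the index of the subgroup at which it occurs. So there are a subgroup $H\subset\Gamma$ and a character $\chi$ of $H$ of order $m$ with
\[
m>C(n),\qquad\varphi(m)>2[\Gamma:H],
\]
where $\varphi$ is Euler's function. By Theorem \ref{thmA}, $M_H$ is acyclic.

Choose $g\in H$ with $\chi(g)$ of order $m$. The restriction of $\rho=\Ind_H^\Gamma\chi$ to $\langle g\rangle$ is a sum of $[\Gamma:H]$ characters, and at least one has order $m$. Those of order $m$ determine some of the $\varphi(m)/2$ infinite places of the factor $\Q(e^{2\pi i/m})$ of $\Q[\langle g\rangle]$, but not all of them. By Dirichlet's unit theorem, this field has an integral unit of modulus larger than one at each of these places. Extend it by $1$ in the other factors. A power $u$ of the result is a unit of $\Z[\langle g\rangle]$, and $|\det\rho(u)|>1$.

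Let $M_j$ be the other end of the $h$-cobordism on $M$ with torsion $u^j$. By (T4), the numbers $|\tau((M_j)_H,\chi)|$ are pairwise distinct. Theorem \ref{thmA} allows finitely many values, so only finitely many $M_j$ admit $\sec\ge0$. Each manifold has finitely many pairs $(H,\chi)$, so by (T1) the $M_j$ represent infinitely many homeomorphism types.

The universal cover of the $h$-cobordism is a product. So is its product with $\sph^3$, by the product formula \cite{KS} and the $s$-cobordism theorem. The $h$-cobordism can be built with handles of index $2$ and $3$, so $M_j$ arises from $M$ by surgeries of codimension at least $n-2\ge3$. The metric on $M$ is not flat, so it is conformal to one of positive scalar curvature. By \cite{GL}, $M_j$ admits positive scalar curvature.
\end{proof}

\begin{rem}
Belegradek, Kwasik and Schultz \cite{BKS} looked for an open manifold with infinitely many non-diffeomorphic souls of codimension less than four, and proposed infinite families as possible souls of codimension one. Let $L$ be a lens space of dimension at least $5$ whose fundamental group has large prime order. Every soul of $L\times\R$ is $h$-cobordant to $L$. By Theorem \ref{thmB}, only finitely many of the infinitely many manifolds $h$-cobordant to $L$ occur as souls.
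\end{rem}

For a non-zero element $x$ of a cyclotomic field, let $\|x\|$ be the average of $\big|\log|x'|\big|$ over the Galois conjugates $x'$ of $x$. Then $\|xy\|\le\|x\|+\|y\|$ and $\|x^j\|=|j|\,\|x\|$, and roots of unity have norm zero. If $z\ne1$ is a root of unity, then $\log|1-z'|\le\log2$ for all conjugates $z'$. The average of these logarithms is non-negative, since $1-z$ is an algebraic integer. So $\|1-z\|\le2\log2$, and \eqref{eqmain} gives a bound that does not depend on the order of the character:
\begin{equation}\label{eqheight}
\|\tau(M,\chi)\|\le2C(n)\log2 .
\end{equation}

The monodromy of $z_0^{a_0}+\dots+z_k^{a_k}$ has characteristic polynomial
\begin{equation}\label{eqDelta}
\Delta(t)=\prod(t-\eta_0\cdots\eta_k),\qquad\eta_j^{a_j}=1,\quad\eta_j\ne1 .
\end{equation}
If $k\ge3$ and two of the exponents are each prime to all the others, then $\Sigma(a_0,\dots,a_k)$ is a homotopy sphere. See \cite{Br,Mi3} for both facts.

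\begin{proof}[Proof of Theorem \ref{thmC}]
Consider exponents $(b_1,\dots,b_{s+2},a,a)$ with $a\geq3$ prime to all $b_j$, and suppose $p>C(n)$ divides none of them. Let $P$ be the polynomial \eqref{eqDelta} for $(b_1,\dots,b_{s+2})$. A product of two non-trivial $a$-th roots of unity takes the value $1$ exactly $a-1$ times, and every other value $a-2$ times. Taking $a$-th powers permutes the roots of $P$. Therefore
\[
\Delta(t)=P(t)\,P(t^a)^{a-2}.
\]
Let $\omega$ be a primitive $p$-th root of unity. The numbers $P(\omega)$ and $P(\omega^a)$ are Galois conjugate. So Proposition \ref{propBrieskorn} gives, for every non-trivial character,
\begin{equation}\label{eqlower}
\|\tau(\Sigma/\Z_p,\chi)\|\ge(a-3)\|P(\omega)\|-2(s+5)\log2 .
\end{equation}

\smallskip
(1) Take $(b_j)=(2,\dots,2,3,5)$. Then $\Sigma$ is a homotopy sphere, and $P$ is the cyclotomic polynomial of order $15$ or $30$. Comparing with Riemann sums gives
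\[
\liminf_{p\to\infty}\|P(\omega)\|\ge\int_0^1\max\{0,\log|P(e^{2\pi ix})|\}\,dx>0 .
\]
So for large $p$ and $a$, \eqref{eqlower} is incompatible with \eqref{eqheight}.

If $s\ge1$, the reciprocals of the exponents add up to more than $\frac12+\frac13+\frac15>1$. Under this condition $\Sigma$ has a Sasakian metric of positive Ricci curvature whose Reeb field generates the circle action \cite{BGN}. It descends to $\Sigma/\Z_p$.

It remains to identify the smooth structure, for which we use \cite{Br,Mi3}. If $s$ is even, then $\Delta(-1)=1$, so the Arf invariant vanishes and $\Sigma$ is standard. If $s$ is odd, $\Sigma$ is standard when the signature of the Milnor fiber is divisible by $8|bP_{n+1}|$. This signature counts the integer vectors with $0<x_j<a_j$, with the sign $+$ or $-$ according as $\sum x_j/a_j$ lies in $(0,1)$ or $(1,2)$ modulo $2$. Thus it is an integral combination of $(a-1)^2$ and the numbers
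\[
\nu_c=\#\{(x,x'):0<x,x'<a,\ x+x'<ca/30\},\qquad0<c<60,\quad c\ne30 .
\]
Let $a=30b+1$. Then $\nu_c=cb(cb-1)/2$ for $c<30$, and $\nu_c=(a-1)^2-\nu_{60-c}$ for $c>30$. So $\Sigma$ is standard, and $a$ is prime to $30p$, whenever $16p\,|bP_{n+1}|$ divides $b$.

\smallskip
(2) Here $s\ge2$. Fix $p$, and let $a$ be large and prime to $2p$. By the prime number theorem for arithmetic progressions, there are distinct primes $c_1,\dots,c_s\equiv2\pmod p$ between $a$ and $\frac{s+3}{s+2}a$. Take $(b_j)=(2,2,c_1,\dots,c_s)$. Then $\Sigma$ is a homotopy sphere. Its $k+1=s+4$ exponents satisfy
\[
1<\sum_j\frac1{a_j}<1+\frac{s+2}{a}<1+\frac{k}{\max_ja_j}.
\]
By Liu, Sano and Tasin \cite{LST}, the outer inequalities imply that $\Sigma$ has a Sasaki--Einstein metric whose Reeb field generates the circle action. It descends to $\Sigma/\Z_p$.

The polynomial for $(2,2)$ is $t-1$, and adding the exponent $c_j$ replaces $P(t)$ by $P(t^{c_j})/P(t)$. Since $c_j\equiv2\pmod p$, we get $P(\omega)=Q(\omega)$, where
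\[
Q(t)=\prod_{j=0}^s\big(t^{2^j}-1\big)^{(-1)^{s-j}\binom sj}.
\]
This rational function vanishes at the primitive $2^s$-th roots of unity. So if $p$ is large in terms of $s$, some conjugate of $Q(\omega)$ has modulus less than one, and $\|Q(\omega)\|>0$. By \eqref{eqlower}, $\|\tau\|\to\infty$ as $a\to\infty$. Hence infinitely many of the quotients are distinct, and for large $a$ they violate \eqref{eqheight}.
\end{proof}

\begin{rem}
The cohomogeneity one examples of \cite{GVWZ} behave differently. For $\Sigma(c,2,\dots,2)$ with $c$ and $k$ odd, Proposition \ref{propBrieskorn} gives $\tau\doteq(1-\omega^{2c})(1-\omega^2)^{k-1}$, which is the torsion of a linear lens space. No obstruction could arise here, because cohomogeneity one manifolds have invariant metrics of almost non-negative curvature \cite{ST}. We do not know whether every non-negatively curved homotopy lens space with large fundamental group has the torsion of a linear one.
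\end{rem}

\appendix

\section{Torsion of Cyclic Quotients of Brieskorn Manifolds}\label{app}

\begin{prop}\label{propBrieskorn}
Let $\Sigma=\Sigma(a_0,\dots,a_k)$ with $k\ge2$, and let $p$ be a prime not dividing $d=\operatorname{lcm}(a_j)$. Let $\chi$ be a non-trivial character of $\Z_p$, and let $\omega$ be the $p$-th root of unity with $\omega^d=\chi(e^{2\pi i/p})$. Then $\Sigma/\Z_p$ is acyclic and
\[
\tau(\Sigma/\Z_p,\chi)\doteq\frac{\prod_{j=0}^k(1-\omega^{a_j})}{1-\omega}\;\Delta(\omega)^{(-1)^{k+1}} .
\]
\end{prop}

\begin{proof}
The group $\Z_p$ lies in a circle, so it acts trivially on the homology of $\Sigma$. Hence $\Sigma/\Z_p$ is acyclic. The group also acts freely on $\sph^{2k+1}$, with quotient a lens space $L$. The $j$-th coordinate circle of $L$ has holonomy $\omega^{a_j}$, so $\tau(L)\doteq\prod_j(1-\omega^{a_j})$ by \cite[\S12]{Mi1}.

Write $L=T\cup E$, where $T$ comes from a circle invariant tubular neighborhood of $\Sigma$ and $E$ is the closure of its complement. Then $\tau(T)\doteq\tau(\Sigma/\Z_p)$. The boundary $\partial T$ is an oriented circle bundle over $\Sigma/\Z_p$. Its twisted chain complex is an extension of two copies of that of the base, with degrees differing by one. So $\partial T$ is acyclic and $\tau(\partial T)\doteq1$.

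Let $f=\sum z_j^{a_j}$. The Milnor fibration $f/|f|$ has a fiber $F$ homotopy equivalent to a wedge of $k$-spheres. Its monodromy is the action $\mu$ of $e^{2\pi i/d}$, with characteristic polynomial $\Delta$ on $H_k(F)$, see \cite{Mi3}. Since $f(\lambda\cdot z)=\lambda^df(z)$, the map $(f/|f|)^p$ fibers $E$ over the circle with the same fiber. Its monodromy is induced by $e^{2\pi i/dp}$. Choose integers with $up+vd=1$. Then
\[
e^{2\pi i/dp}=(e^{2\pi i/d})^u\,(e^{2\pi i/p})^v,\qquad\chi(e^{2\pi i/p})^v=\omega ,
\]
so the twisted monodromy is $\omega^{\pm1}\mu_*^{\pm u}$. As $u$ is prime to $d$, the map $\mu_*^{\pm u}$ has the same eigenvalues as $\mu_*$. They are $d$-th roots of unity and are permuted by inversion. By (T3), $E$ is acyclic and $\tau(E)\doteq(1-\omega)\Delta(\omega)^{(-1)^k}$. The formula now follows from (T2).
\end{proof}

\end{document}
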